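\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\intr}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}

\title[Minimizing geodesics and Ambrose's problem]{Holonomy of tilings and Ambrose's problem for minimizing geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which topological information is carried by the parallel translation of curvature along the minimizing geodesics from a point. Two closed connected oriented manifolds of dimension $n\geq3$ admit metrics with the same tangent cut locus and the same curvature along minimizing geodesics if and only if they have the same Euler characteristic and Pontryagin numbers. The metrics can always be chosen non-isometric, and the agreement can be made to last for any multiple less than $2$ of the cut time. In particular, the version of Ambrose's problem that uses only minimizing geodesics has a negative answer on $S^n$ for every $n\geq3$. The main step is a computation of the holonomy obtained by developing paths from one tiled manifold into another.
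\end{abstract}

\maketitle

\section{Introduction}
A closed Riemannian manifold is a ball with its boundary glued up. The ball is swept out by the minimizing geodesics from a point, and by a classical lemma of Cartan, its metric is determined by the parallel translation of curvature along those geodesics. The gluing happens along the cut locus, and it has to produce a smooth metric. Does this leave any choice in how to glue?

Some choice can come from the fundamental group, so the question is most interesting for simply connected manifolds. Ambrose \cite{Ambrose} proved that a complete simply connected manifold is determined by its curvature along the broken geodesics from a point, and conjectured that unbroken geodesics suffice. For surfaces, this was proved by Hebda \cite{Hebda87} under a regularity hypothesis on the cut locus, later verified in \cite{Hebda94} and \cite{Itoh}. Hebda's argument works with curves in the tangent cut locus, so it follows geodesics only for as long as they minimize. In higher dimensions, the conjecture was proved for generic metrics in \cite{Hebda10}, and by another method for generic $3$-manifolds in \cite{Angulo}, with hypotheses that reach beyond the cut locus. It is also shown in Section 3 of \cite{Angulo} that the curves needed for Hebda's argument can fail to exist in dimension $3$. That rules out the method, but it leaves undecided whether minimizing geodesics determine the manifold. We call this \emph{Ambrose's problem for minimizing geodesics}.

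We will show that the answer is negative in every dimension $n\geq3$, and we will find exactly which topological information survives. By Theorem \ref{main}, \emph{two closed connected oriented $n$-manifolds can be given metrics that are indistinguishable along minimizing geodesics if and only if they have the same Euler characteristic and Pontryagin numbers}. The metrics can be taken non-isometric even when both manifolds are spheres, and they can be made to agree until almost twice the cut time. For example, every closed connected orientable $3$-manifold has a metric that can be cut open along a cut locus and reglued into a smooth metric on $S^3$. These examples do not contradict Ambrose's original conjecture, whose hypothesis concerns geodesics of all lengths.

One step of our proof resembles Erickson's intrinsic description of holonomy for Cartan geometries \cite{Erickson}. There, a path is read as a list of instructions to be carried out in the model, and holonomy is what the instructions for closed paths do in the model. It measures the failure of development to define a map on points. Our setting is finite, with two manifolds built from the same tiles and one of them playing the role of the model. The holonomy is then a permutation group, and it is either trivial or contains every even permutation. This supplies enough paths with corresponding endpoints in both manifolds to fuse all of the tiles into one, without changing the topology of either manifold.

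The paper is arranged as follows. Section \ref{preliminaries} fixes terminology and adapts a lemma of Weinstein \cite{Weinstein}. In Section \ref{dissections}, we introduce collared dissections and show that a connected one can be turned into a pair of cut loci. In Section \ref{censuses}, we use cobordism to build two manifolds with the same characteristic numbers out of the same local patterns. Section \ref{holonomy} computes the holonomy of the resulting tilings and uses it to produce a connected dissection. The main theorem and its consequences are in Section \ref{applications}.

\section{Preliminaries}\label{preliminaries}
Throughout, $n\geq3$, and manifolds and metrics are $C^\infty$. We write $B(x,r)$ for an open metric ball and $\inj$ for the injectivity radius. An \emph{isometry} is a diffeomorphism preserving the metric tensors. By considering lengths of paths, an isometry $\psi:O\to O'$ between open subsets of closed manifolds takes $B(y,r)$ onto $B(\psi(y),r)$ whenever these balls lie in $O$ and $O'$.

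The orthonormal frame bundle $\mathscr{G}$ of a Riemannian $n$-manifold $M$ carries a Cartan connection $\omega$ modeled on Euclidean space. As in \cite{Erickson}, we write $\Omega^\omega_u$ for the curvature expressed in the frame $u$. If $u$ is a frame at $p$ and $X\in\R^n$, then $\exp(\omega^{-1}(X))u$ is the endpoint of the path from $u$ whose development is the segment from $0$ to $X$. In other words, it is the parallel translate of $u$ along the geodesic $t\mapsto\exp_p(tuX)$, $0\leq t\leq1$.

Suppose $M$ is closed and connected. The \emph{segment domain} $\Seg(u)$ is the set of $X\in\R^n$ for which this geodesic minimizes until some time greater than $1$. It is open and star-shaped, its boundary is the tangent cut locus, and $\exp_p\circ u$ maps it diffeomorphically onto the complement of the cut locus $\Cut(p)$, which has measure zero.

\begin{definition}
Let $u_1$ and $u_2$ be orthonormal frames of closed connected Riemannian $n$-manifolds $M_1$ and $M_2$, and let $\Lambda\geq1$. We say that $(M_1,u_1)$ and $(M_2,u_2)$ are \emph{$\Lambda$-congruent} if $\Seg(u_1)=\Seg(u_2)$ and
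\[\Omega^{\omega_1}_{\exp(\omega_1^{-1}(X))u_1}=\Omega^{\omega_2}_{\exp(\omega_2^{-1}(X))u_2}\qquad\text{for all }X\in\Lambda\cdot\Seg(u_1).\]
\end{definition}

By Cartan's lemma (Lemma 1.35 of \cite{CheegerEbin}), $1$-congruence is equivalent to the existence of an isometry $M_1\setminus\Cut(p_1)\to M_2\setminus\Cut(p_2)$ taking $u_1$ to $u_2$, where $p_i$ is the basepoint of $u_i$.

Weinstein \cite{Weinstein} observed that any embedded ball can be made into a geodesic ball by changing the metric inside it, and he used balls that come close to every point to control the cut locus. We borrow both ideas. The second item below is an addition that lets us rule out isometries.

\begin{lemma}\label{weinstein}
Let $M_1$ and $M_2$ be closed connected Riemannian $n$-manifolds, $D_1\subset M_1$ a smoothly embedded closed $n$-ball, and $\varphi$ an isometry from a neighborhood of $D_1$ to an open subset of $M_2$. Let $a>0$. Then the metrics can be changed on compact subsets of the interiors of $D_1$ and $\varphi(D_1)$, with $\varphi$ remaining an isometry, so that
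\begin{itemize}
\item for some $p\in D_1$, the map $\exp_p$ takes the closed ball of radius $a$ diffeomorphically onto $D_1$;
\item every isometry $M_1\to M_2$ agrees with $\varphi$ on $D_1$.
\end{itemize}
\end{lemma}
\begin{proof}
By uniqueness of collars, we can parametrize $D_1$ by the Euclidean ball of radius $a$ so that, near the boundary, the radii are unit speed geodesics normal to $\partial D_1$. There, the metric has the form $dr^2+h_r$ for metrics $h_r$ on $S^{n-1}$. Keep $h_r$ for $r$ near $a$, and extend the family so that $h_r=r^2h$ for $r\leq a/4$, where $h$ is the round metric. We may arrange that no nontrivial element of $\mathrm{O}(n)$ preserves $h_{a/2}$, for instance by multiplying $h$ by a function with bumps of different heights at the $n$ basis vectors.

Fix a positive nonlinear function $f$ on $(0,\infty)$ with $f(r)=r$ outside $[1,2]$. For small $\varepsilon>0$, replace $h_r$ by $\varepsilon^2f(r/\varepsilon)^2h$ on $[\varepsilon,2\varepsilon]$, and transfer the resulting metric to $\varphi(D_1)$. The first item holds with $p$ the origin.

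If $\varepsilon$ is small enough, then in both manifolds the norm of the curvature is maximal precisely on a union of spheres about the origin, with radii in $[\varepsilon,2\varepsilon]$. Let $r_*$ be the largest radius. The exterior of the closed ball of radius $r_*$ is the component of largest volume in the complement of these spheres, so an isometry $M_1\to M_2$ matches the two balls of radius $r_*$. It therefore matches their centers, which are the points farthest from their boundaries. In our coordinates, it is then an element of $\mathrm{O}(n)$ preserving $h_{a/2}$, hence the identity.
\end{proof}

\section{Collared dissections}\label{dissections}
It is difficult to place a cut locus exactly on a prescribed set. We avoid doing so by asking each piece of a dissection to remember a neighborhood of itself, as the collared tiles of \cite{AndersonPutnam} do. The cut loci can then fall wherever they like, and they will fall in corresponding places.

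\begin{definition}\label{dissection}
A \emph{collared dissection} of closed connected oriented Riemannian $n$-manifolds $M_1$ and $M_2$ consists of the following:
\begin{itemize}
\item dense open sets $U_i\subseteq M_i$ and an orientation-preserving isometry $\varphi:U_1\to U_2$;
\item dense open sets $V_i\subseteq U_i$ with finitely many components, called \emph{rooms};
\item \emph{labels} $\lambda_i:V_i\to Z$, taking each room diffeomorphically onto a component of a manifold $Z$.
\end{itemize}
We require each point of $M_1$ to have a neighborhood $N$ such that the germ of $\varphi$ at any point of $N\cap U_1$ extends to a local isometry $\psi:N\to M_2$ that \emph{preserves labels}, meaning that $\psi^{-1}(V_2)=N\cap V_1$ and $\lambda_2\circ\psi=\lambda_1$ on this set. The dissection is \emph{connected} if $U_1$ is connected.
\end{definition}

In particular, $\varphi$ itself preserves labels. Different germs of $\varphi$ may have different extensions to $N$, and this is how the two gluings are allowed to differ.

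\begin{proposition}\label{cutloci}
Suppose $M_1$ and $M_2$ have a connected collared dissection, and let $1\leq\Lambda<2$. After changing each metric inside a ball, there are positively oriented frames $u_i$ such that $(M_1,u_1)$ and $(M_2,u_2)$ are $\Lambda$-congruent. If $\varphi$ has no continuous extension to $M_1$, then the new metrics can be chosen non-isometric.
\end{proposition}
\begin{proof}
We will find a nearly dense ball in $U_1$ that is respected by all of the local extensions of $\varphi$, and then apply Lemma \ref{weinstein}.

By the Lebesgue number lemma, there is a $\rho>0$, smaller than both injectivity radii, such that the germ of $\varphi$ at each $x\in U_1$ extends to a label-preserving local isometry $\psi_x$ on $B(x,\rho)$. Since it commutes with exponential maps, $\psi_x$ is an isometry onto $B(\varphi(x),\rho)$.

Discard the unused components of $Z$, and choose a small closed ball in each of the others. Their preimages under $\lambda_1$ are disjoint balls, one in each room. Since $U_1$ is connected, we can join these balls in the pattern of a tree by disjoint embedded arcs in $U_1$ that meet the balls only at their endpoints, transversely. Let $A$ be the union of the arcs. Choose $0<\delta<\rho/3$ such that $A$ is farther than $7\delta$ from $M_1\setminus U_1$, and $\varphi(A)$ is farther than $7\delta$ from $M_2\setminus U_2$.

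The set $A'=\lambda_1(A\cap V_1)$ is closed in $Z$ and is a finite union of $1$-dimensional submanifolds. As $n\geq3$, it does not disconnect any connected open set. By pushing out thin fingers that avoid $A'$, we can therefore enlarge the chosen balls in $Z$ to smooth closed balls containing any given finite subset of $Z\setminus A'$. Let $F$ be the union of the enlarged balls and set $F_i=\lambda_i^{-1}(F)$. Since $V_i$ is dense, we may arrange that every point of $M_i$ is within $\delta$ of $F_i$, for both $i$. Thickening the arcs now joins the components of $F_1$ into a smooth closed ball $D_1\subset U_1$ that contains $F_1$ and agrees with it outside the $\delta$-neighborhood of $A$. Likewise, $D_2=\varphi(D_1)$ contains $F_2$ and agrees with it outside the $\delta$-neighborhood of $\varphi(A)$.

We claim that, for every $x\in\partial D_1$,
\begin{equation}\label{sameball}
\psi_x\big(D_1\cap B(x,3\delta)\big)=D_2\cap B(\varphi(x),3\delta).
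\end{equation}
If $B(x,3\delta)\subseteq U_1$, then $\psi_x=\varphi$ on this connected set, and \eqref{sameball} follows. The same reasoning applies to the inverse maps if $B(\varphi(x),3\delta)\subseteq U_2$. Otherwise, the two balls miss the $\delta$-neighborhoods of $A$ and $\varphi(A)$, so we may replace $D_i$ by $F_i$, and \eqref{sameball} holds because $\psi_x$ preserves labels.

Let $\gamma_1$ and $\gamma_2$ be the outward unit normal geodesics from $x\in\partial D_1$ and $\varphi(x)\in\partial D_2$, so that $\gamma_2=\psi_x\circ\gamma_1$ on $[0,3\delta)$. We have $d(\gamma_i(t),D_i)=t$ if and only if $B(\gamma_i(t),t)$ misses $D_i$. For $t\leq\delta$, this condition does not depend on $i$, by \eqref{sameball}, and for $t>\delta$ it fails for both $i$. Thus, the last time $c(x)\leq\delta$ at which it holds is the same in the two manifolds. A tubular neighborhood of $\partial D_1$ gives a uniform bound $c(x)\geq c_0>0$. Since $\gamma_i(c(x))$ is at distance $c(x)$ from $D_i$, we also have
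\begin{equation}\label{noreturn}
\gamma_i(t)\notin D_i\qquad\text{for }0<t<2c(x).
\end{equation}

Apply Lemma \ref{weinstein} with $a=(2-\Lambda)c_0$. Let $u_1$ be a positively oriented orthonormal frame at $p_1=p$, and let $u_2=\varphi_*u_1$ and $p_2=\varphi(p)$. Distances to $D_i$ have not changed, and $d(p_i,y)=a+d(D_i,y)$ for $y\notin D_i$. The geodesic from $p_1$ through $x$ and the corresponding geodesic from $p_2$ continue as $\gamma_1$ and $\gamma_2$, so both have cut time $a+c(x)$. Hence $\Seg(u_1)=\Seg(u_2)$.

By \eqref{noreturn}, until time $a+2c(x)$ these two geodesics are related by local isometries of the new metrics, first by $\varphi$ and then by $\psi_x$, and these maps agree near $x$. Their curvatures in parallel frames therefore agree until that time. Our choice of $a$ gives $\Lambda(a+c(x))\leq a+2c(x)$, which proves $\Lambda$-congruence.

Finally, an isometry between the new metrics would agree with $\varphi$ on $D_1$. It would thus also be an isometry between the old metrics, and so it would agree with $\varphi$ on the connected set $U_1$, giving a continuous extension.
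\end{proof}

\section{Censuses}\label{censuses}
To produce dissections, we first arrange for the two manifolds to contain the same local patterns, each the same number of times. Characteristic numbers can be computed by counting local patterns, as in \cite{LevittRourke}, so they are natural obstructions. In this section, we show that the Euler characteristic and Pontryagin numbers are the only ones. All $n$-manifolds here are oriented, but they need not be connected.

\begin{definition}
A \emph{marking} of a closed Riemannian $n$-manifold $(M,g)$ is a finite set $P\subset M$ with a positively oriented basis $b_x:\R^n\to T_xM$ at each $x\in P$. It is a \emph{net} if
\[d(y,P)<\min\{1,\inj(y)\}\qquad\text{for all }y\in M.\]
An \emph{isomorphism} between open subsets of marked manifolds is an orientation-preserving isometry that matches the marked points and their bases. The \emph{type} of $x\in P$ is the isomorphism class of the pointed ball $(B(x,10),x)$. The \emph{census} $\cen(M,g,P)$ is the sum of the types of all $x\in P$, in the free abelian group $\mathscr{A}$ on the set of types.
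\end{definition}

The bases need not be orthonormal, so we can vary the metric without changing the marking. If the metric and marking are changed only on a compact set $K$, then distances to $K$ are unaffected, and only points within $10$ of $K$ can change type. Thus, the change in the census depends only on the old and new data in the $20$-neighborhood of $K$.

\begin{definition}
An \emph{elementary change} is a pair of metrics with nets, $(g,P)$ and $(g',P')$, on one closed $n$-manifold $N$, such that both injectivity radii exceed $1$ and the data agree outside a compact set $K$ whose closed $30$-neighborhood lies in the interior of an embedded closed ball. We denote by $\mathscr{S}\leq\mathscr{A}$ the subgroup generated by the differences $\cen(N,g',P')-\cen(N,g,P)$ of all elementary changes.
\end{definition}

\begin{lemma}\label{independence}
Let $g$ and $g'$ be metrics on a closed $n$-manifold $M$. For all sufficiently large $L$, and all nets $P$ for $L^2g$ and $P'$ for $L^2g'$,
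\[\cen(M,L^2g,P)\equiv\cen(M,L^2g',P')\pmod{\mathscr{S}}.\]
\end{lemma}
\begin{proof}
Choose a partition of unity $f_1,\dots,f_k$ with each $f_j$ supported in the interior of an embedded closed ball, and set $g_j=g+(f_1+\cdots+f_j)(g'-g)$ for $0\leq j\leq k$. For large $L$, all of the metrics $L^2g_j$ have injectivity radius greater than $40$, and for all of them, each support is farther than $30$ from the boundary of its ball. Choose a marking $P_*$, disjoint from $P\cup P'$, that is a net for every $L^2g_j$.

Pass from $P$ to $P\cup P_*$ to $P_*$ one point at a time, then change the metric through the sequence $L^2g_j$, and then pass from $P_*$ to $P_*\cup P'$ to $P'$ one point at a time. Each step is an elementary change.
\end{proof}

Consider the group of sequences in $\mathscr{A}/\mathscr{S}$, indexed by positive integers $L$, modulo sequences that are eventually zero. By Lemma \ref{independence}, the sequence $\cen(M,L^2g,P_L)$ defines an element $[M]$ of this group that does not depend on the metric $g$ or the nets $P_L$. It is invariant under orientation-preserving diffeomorphisms and additive under disjoint unions. By pulling back metrics and nets, we also see that a $k$-sheeted cover of $M$ has invariant $k[M]$.

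\begin{lemma}\label{regluing}
Let $B$ be a compact oriented $n$-manifold, and let $\tau_1$ and $\tau_2$ be commuting, fixed-point-free, orientation-reversing involutions of $\partial B$. Then the closed manifolds obtained by gluing along them satisfy $[B/\tau_1]=[B/\tau_2]$.
\end{lemma}
\begin{proof}
Take a metric on $\partial B$ invariant under both involutions, and extend it to a metric on $B$ that is a product near the boundary. After scaling by any large $L$, we have a product collar $\partial B\times[0,30)$, and both quotients have injectivity radius greater than $10$.

The orientation-preserving isometric involution $\kappa=\tau_1\tau_2$ acts on the collar. On each component, it is the identity or has a nowhere dense fixed set. We can therefore choose a marking of $\intr B$ that comes within $1/2$ of every point and is $\kappa$-invariant in the collar, bases included. It gives a net in each quotient.

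The image of the collar in $B/\tau_i$ is double covered by $\partial B\times(-30,30)$, with deck transformation $(y,t)\mapsto(\tau_iy,-t)$. By $\kappa$-invariance, the marking pulled back to this cover is the same for $i=1$ and $i=2$. The type of a marked point within $10$ of $\partial B$ can be read in the cover, and the type of any other marked point can be read in $B$. Thus, the censuses agree.
\end{proof}

The first half of the next proof is the standard computation for cutting and pasting invariants; compare \cite{KKNO}. The second half removes the torsion in the oriented cobordism group $\Omega^{SO}_n$.

\begin{proposition}\label{numbers}
If closed oriented $n$-manifolds $M_1$ and $M_2$ have the same Euler characteristic and Pontryagin numbers, then $[M_1]=[M_2]$.
\end{proposition}
\begin{proof}
If $A$ and $A'$ have boundary $\Sigma$, and $C$ and $C'$ have boundary $-\Sigma$, then Lemma \ref{regluing}, applied to the disjoint union of all four, gives
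\[[A\cup C']-[A\cup C]=[A'\cup C']-[A'\cup C].\]
Consequently, passing a handle of index $j$ in an oriented cobordism changes the invariant of the level set by an element $c_j$ that depends only on $j$. We have $c_0=[S^n]=-c_{n+1}$, and a cancelling pair of handles shows that $c_j+c_{j+1}=0$. For an oriented cobordism $W$ from $M$ to $M'$, it follows that
\begin{equation}\label{cobordism}
[M']-[M]=\big(\chi(W)-\chi(M)\big)[S^n].
\end{equation}
For even $n$, the coefficient is $\frac12(\chi(M')-\chi(M))$. For odd $n$, we get $c_0=c_{n+1}$, so $2[S^n]=0$. In that case, $\RP^n$ bounds an oriented disk bundle, so $[\RP^n]$ is a multiple of $[S^n]$ by \eqref{cobordism}, and $[S^n]=2[\RP^n]=0$. In every dimension, then, oriented cobordant manifolds with equal Euler characteristics have equal invariants.

By \cite{Thom}, the classes of $M_1$ and $M_2$ in $\Omega_n^{SO}$ differ by torsion. It remains to show that the torsion subgroup is generated by manifolds $T$ with $\chi(T)=0$ and $[T]=0$.

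For $k$ odd and $l$ even, the Dold manifold
\[P(k,l)=(S^k\times\CP^l)/\big((x,z)\sim(-x,\bar z)\big)\]
is orientable, and a reflection of $S^k$ induces an orientation-reversing involution of it. Let $Q(k,l)$ be the mapping torus of this involution. Let $\mathfrak{W}$ be the algebra of unoriented cobordism classes of manifolds whose first Stiefel--Whitney class is induced by a map to $S^1$. We use two results of Wall \cite{Wall}. First, $\mathfrak{W}$ is generated by manifolds $P(k,l)$ and $Q(k,l)$ of this kind together with complex projective spaces. Second, taking a regular fiber of the map to $S^1$ defines a homomorphism $\mathfrak{W}_{n+1}\to\Omega_n^{SO}$ whose image is the torsion subgroup.

Applying this homomorphism to monomials shows that the torsion is generated by manifolds
\[T=\big((\R^{r-1}\times X_1\times\cdots\times X_r)/\Z^{r-1}\big)\times Y,\qquad r\geq1.\]
Here $Y$ is closed and oriented, $X_j$ is a Dold manifold as above with involution $\alpha_j$, and the $j$th generator of $\Z^{r-1}$ acts by a unit translation on $\R^{r-1}$ and by $\alpha_j\alpha_r$ on the other factors.

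If $r\geq2$, then $T$ is the mapping torus of an orientation-preserving involution of an oriented manifold $F$. Lemma \ref{regluing}, with $B=F\times[0,1]$, gives $[T]=[F\times S^1]$. If $r=1$, then we take $B=D^k\times\CP^l\times Y$, with boundary involutions $(x,z,y)\mapsto(-x,\bar z,y)$ and $(x,z,y)\mapsto(-x,z,y)$, to get $[T]=[\RP^k\times\CP^l\times Y]$. In both cases $\chi(T)=0$, and the manifold on the right is an oriented boundary with Euler characteristic zero. Hence $[T]=0$.
\end{proof}

Since elementary changes take place in balls, they can be carried out inside any manifold we like. This lets us dispose of $\mathscr{S}$.

\begin{proposition}\label{equalcensus}
If closed connected oriented $n$-manifolds $M_1$ and $M_2$ have the same Euler characteristic and Pontryagin numbers, then they admit metrics and nets with the same census. We may also arrange that $M_1$ has two marked points of the same type at distance greater than $4$.
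\end{proposition}
\begin{proof}
Start with metrics that are flat somewhere, and scale them up. We may assume that both injectivity radii exceed $1$ and that each $M_i$ contains a Euclidean ball of radius $100$ in which the net is the lattice $\frac1n\Z^n$ with its standard bases. By Proposition \ref{numbers}, and since the reverse of an elementary change is elementary, we may also assume that
\begin{equation}\label{defect}
\cen(M_1)-\cen(M_2)=\sum_k\big(\cen(N_k,g_k',P_k')-\cen(N_k,g_k,P_k)\big)
\end{equation}
for finitely many elementary changes. Let $K_k$ and $B_k$ be their compact sets and balls.

Let $B_0$ be the closed unit ball at the center of the Euclidean ball. Make the following change in both manifolds. Embed the $B_k$ disjointly in $\intr B_0$, preserving orientation, and change the metric inside $B_0$ so that it equals $g_k$ on $B_k$. Remove the lattice points in $B_0$, and mark the points of $P_k$ within $30$ of $K_k$. Finally, add finitely many marked points in the compact set $X$ of points that are at distance at most $2$ from $B_0$ and at least $25$ from every $K_k$.

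This changes the two censuses by the same amount. Now, in $M_2$ only, replace $(g_k,P_k)$ by $(g_k',P_k')$ on each $K_k$. This adds the right side of \eqref{defect} to the census of $M_2$, so the censuses become equal.

For $y\notin X$, the ball $B(y,1)$ is isometric to a unit ball in a manifold of injectivity radius greater than $1$, and it still contains a marked point. For $y\in X$, the net condition holds in both manifolds if the added points are dense enough. Thus, the markings are nets. The lattice points $(\pm50,0,\dots,0)$ give the last assertion.
\end{proof}

\section{Holonomy of tilings}\label{holonomy}
For this section, fix closed connected oriented Riemannian $n$-manifolds $M_1$ and $M_2$ with nets $P_1$ and $P_2$ as in Proposition \ref{equalcensus}, and a bijection $\beta:P_1\to P_2$ that preserves types. For $x\in P_1$, let
\[\varphi_x:B(x,10)\to B(\beta(x),10)\]
be the isomorphism taking $x$ to $\beta(x)$. It is unique because it matches the bases at these points.

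The \emph{tile} $T_x$ of $x\in P_i$ is the set of points whose only nearest marked point is $x$. The \emph{wall} between $x$ and $x'$ is the set of points whose nearest marked points are exactly $x$ and $x'$. We call $x$ and $x'$ \emph{adjacent} if their wall is nonempty. If the closures of $T_x$ and $T_{x'}$ meet, then $d(x,x')<2$.

\begin{lemma}\label{tiles}
The tiles are open and have dense union, and $T_x$ is the diffeomorphic image under $\exp_x\circ b_x$ of a star-shaped open set $C_x\subset\R^n$. The walls are smooth hypersurfaces, and the adjacency graph of each $M_i$ is connected.
\end{lemma}
\begin{proof}
Suppose $x$ is a nearest marked point to $y$. Since $d(y,x)<\inj(y)$, the point $y$ is not in $\Cut(x)$. The minimizing segment from $x$ to $y$ lies in $T_x$, except perhaps for $y$. This proves the first sentence.

If $y$ has several nearest marked points, then their distance functions are smooth near $y$, and their gradients at $y$ are distinct unit vectors. Hence the walls are hypersurfaces. Three distinct unit vectors are affinely independent, so the closed set of points with at least three nearest marked points lies in finitely many submanifolds of codimension $2$. Its complement is connected and consists of the tiles and walls, so the graph is connected.
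\end{proof}

The maps $\varphi_x|_{T_x}$ define an isometry $\varphi$ from the union of the tiles of $M_1$ onto the union of the tiles of $M_2$. To compare paths in the two manifolds, we need standard places at which to cross walls. Let $\D$ be the closed unit disk in $\R^{n-1}$. For $z\in\R^{n-1}$, write $z^*=(-z_1,z_2,\dots,z_{n-1})$, and set $J(t,z)=(-t,z^*)$.

\begin{lemma}\label{doors}
There are finite sets $E_i$ of orientation-preserving embeddings $[-2,2]\times2\D\to M_i$, called \emph{doors}, with the following properties.
\begin{itemize}
\item Each door maps $\{t>0\}$ into a tile $T_x$, $\{t<0\}$ into a tile $T_{x'}$, and $\{t=0\}$ into their wall. We say that it \emph{belongs to} $x$. Every nonempty wall meets a door.
\item If $e$ is a door, then so is $e\circ J$, and no other door meets their common image.
\item If $x,x'\in P_1$ and $d(x,x')<2$, then composition with $\varphi_x$ is a bijection from the doors belonging to $x'$ to those belonging to $\varphi_x(x')$.
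\end{itemize}
\end{lemma}
\begin{proof}
To an adjacent pair, associate the marked open set $B(x,3)\cup B(x',3)$ with the distinguished subset $\{x,x'\}$. Isomorphisms between these objects match the two tiles and their wall. An automorphism that fixes $x$ also fixes $b_x$, so it is the identity, and there is at most one other automorphism. If there is one, then it cannot fix the wall pointwise, because it preserves orientation.

In one representative of each isomorphism class occurring in $M_1$ or $M_2$, choose a point of the wall that is moved by the nontrivial automorphism, if that exists. Choose an embedding $e$ as in the first item, centered at this point, and transport $e$ and $e\circ J$ by all isomorphisms onto adjacent pairs in $M_1$ and $M_2$. Distinct pairs $\{e,e\circ J\}$ obtained in this way have distinct centers, so the second item holds if the chosen embeddings are small enough. For the third, the open set associated to any adjacent pair containing $x'$ lies in $B(x,7)$, so $\varphi_x$ restricts to an isomorphism on it, and the same is true for $\varphi_x^{-1}$.
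\end{proof}

The \emph{plan} of a tile $T_x$ is the set $C_x$ together with the halves $\{t>0\}$ of the doors belonging to $x$, written as maps into $C_x$. For each plan that occurs, choose a smooth closed ball in $C_x$ that coincides with $\{t\geq1\}$ near $(0,1]\times\D$ in each of these doors. Such a ball is obtained by placing a small ball behind each door and joining these by thin tubes. Its image $K_x\subset T_x$ is the \emph{hall} of $x$.

Removing $K_x$ and the sets $e((0,1]\times\D)$ from $T_x$ leaves an open set $O_x$. It is connected, since the frontier in $T_x$ of the removed set is connected and has an outer collar. Lemma \ref{doors} gives the following compatibility.
\begin{itemize}
\item[($*$)] If $x,x'\in P_1$ and the closures of $T_x$ and $T_{x'}$ meet, then $\varphi_x$ takes $T_{x'}$ to a tile with the same plan, by the identity in plan coordinates.
\end{itemize}
That tile need not be $T_{\beta(x')}$, and holonomy will measure the discrepancy.

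Identify $P_1$ and $P_2$ with one set $P$ using $\beta$. Identify $E_1$ and $E_2$ with one set $E$ by sending a door $e$ belonging to $x$ to $\varphi_x\circ e$, and write $e^i_s$ for the door of $M_i$ named by $s\in E$. Passing through a door gives two fixed-point-free involutions of $E$, defined by
\[e^i_{\iota_is}=e^i_s\circ J.\]
Let $S_x$ consist of the names of the doors belonging to $x$, together with at least three extra symbols, called \emph{spares}. Choose their number so that $S=\bigsqcup_xS_x$ has odd cardinality at least $7$, and let both $\iota_i$ fix the spares. Set $H=\prod_x\Sym(S_x)$.

We think of $S\to P$ as a finite substitute for a frame bundle. Elements of $H$ move us within the fibers, and a symbol $\iota$ instructs us to go through the door in front of us. Much as in \cite{Erickson}, we define holonomy by taking instructions that close up in one manifold and carrying them out in the other.

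\begin{definition}
The \emph{development} in $M_i$ of a word $\mu_m\iota\mu_{m-1}\cdots\iota\mu_0$, with each $\mu_j\in H$, is the permutation $\mu_m\iota_i\mu_{m-1}\cdots\iota_i\mu_0$ of $S$. The \emph{holonomy group} $\Hol\leq\Sym(S)$ consists of the developments in $M_1$ of the words whose development in $M_2$ is the identity.
\end{definition}

The next proof is an instance of Goursat's lemma.

\begin{lemma}\label{goursat}
Either $\Hol$ is trivial and $\iota_1=\iota_2$, or $\Hol$ contains the alternating group. In both cases, for every even permutation $w$ of $S$, there is a word whose development is $w$ in both $M_1$ and $M_2$.
\end{lemma}
\begin{proof}
The pairs of developments of words form a subgroup $G\leq\Sym(S)\times\Sym(S)$. If $s\in S_x$ names a door and $s'\in S_x$ is a spare, then conjugating the transposition $(s\ s')\in H$ by $\iota_i$ gives $(\iota_is\ \,s')$. Since the adjacency graph is connected, these transpositions and $H$ generate $\Sym(S)$. Thus, both projections of $G$ are surjective, and $\Hol=\{\nu:(\nu,1)\in G\}$ is normal in $\Sym(S)$. It is therefore trivial or contains the alternating group.

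If $\Hol$ is trivial, then sending developments in $M_2$ to developments in $M_1$ is a well-defined automorphism of $\Sym(S)$ fixing $H$ pointwise. As $|S|\neq6$, it is conjugation by a permutation commuting with $H$. This permutation is the identity, because each $S_x$ has at least three elements. Hence $G$ is the diagonal subgroup, so $\iota_1=\iota_2$ and $(w,w)\in G$.

Otherwise, write $w$ as a product of commutators and lift it to $G$ under the second projection. This gives $(\nu,w)\in G$ with $\nu$ even, and multiplying by $(w\nu^{-1},1)\in G$ gives $(w,w)\in G$.
\end{proof}

We could connect the tiles by attaching the same $1$-handles to both manifolds, but this would change their topology. Lemma \ref{goursat} provides a single collection of arcs that closes up, in each manifold separately, into circles cancelling these handles.

\begin{proposition}\label{connect}
The oriented manifolds $M_1$ and $M_2$ admit metrics with a connected collared dissection. If $\iota_1\neq\iota_2$, then its isometry has no continuous extension to $M_1$.
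\end{proposition}
\begin{proof}
Let $w$ be a cyclic permutation of all of $S$. It is even because $|S|$ is odd, so Lemma \ref{goursat} gives $\mu_0,\dots,\mu_m\in H$ with
\begin{equation}\label{word}
\mu_m\iota_i\mu_{m-1}\cdots\iota_i\mu_0=w\qquad\text{for }i=1,2.
\end{equation}
Since $\iota_i^2=1$, we may take $m\geq2$. For $s\in S_x$, we refer to $T_x$ and $K_x$ as the tile and hall of $s$.

\emph{Step 1: necks.} For each $s\in S$, remove small balls from the interiors of the halls of $s$ and $w(s)$, and join the resulting boundary spheres by a neck $S^{n-1}\times[-1,1]$, respecting orientation. Do this in the same way in both manifolds, with all of the balls disjoint, and call the results $M_i^+$. We count each half of a neck as part of the hall and tile to which it is attached. The union $U_i^+$ of the tiles and necks is connected because $w$ is a cycle, and $\varphi$ extends to a diffeomorphism $U_1^+\to U_2^+$. Choose metrics $g_i^+$ that agree with the original ones outside the halls and for which $\varphi$ is an isometry. We identify $U_1^+$ with $U_2^+$ by $\varphi$.

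\emph{Step 2: tubes.} Choose maps $d_1,\dots,d_m:\D\to\intr\D\cap\{z_1>0\}$ with disjoint images, each a positive homothety followed by a translation. For $s\in S$ and $0\leq j\leq m$, we define disjoint orientation-preserving embeddings $\gamma^i_{s,j}:[-1,1]\times\D\to M_i^+$, called \emph{gates}.
\begin{itemize}
\item If $j=0$, then the gate lies in the neck of $s$. It crosses the middle sphere transversely at $t=0$, going from the tile of $w(s)$ to the tile of $s$, and it does not depend on $i$.
\item If $j\geq1$ and $s$ is a spare, then the gate lies in the interior of the hall of $s$ and does not depend on $i$.
\item If $j\geq1$ and $s\in E$, then $\gamma^i_{s,j}(t,z)=e^i_s(t,d_jz)$.
\end{itemize}
The front half $\{t>0\}$ of $\gamma^i_{s,j}$ lies in the tile of $s$ and does not depend on $i$. For $j\geq1$, the same holds for the back half $\{t<0\}$ of $\gamma^i_{\iota_is,j}$, since for $s\in E$ it is given by $e^i_s(-t,(d_jz)^*)$.

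For each $(s,j)$, choose an embedding $\sigma_{s,j}$ of $(0,1)\times\D$ into the tile of $s$, independent of $i$, such that
\[\sigma_{s,j}(\tau,z)=\begin{cases}
\gamma^i_{s,j}(3\tau,z)&\text{if }\tau\leq\frac13,\\
\gamma^i_{\iota_i\mu_js,\,j+1}(3\tau-3,z)&\text{if }\tau\geq\frac23\text{ and }j<m,\\
\gamma^i_{w^{-1}\mu_ms,\,0}(3\tau-3,z)&\text{if }\tau\geq\frac23\text{ and }j=m.
\end{cases}\]
We take the open middle thirds in the interiors of the halls, away from the middle spheres of the necks. These embeddings exist, with disjoint images, because the halls are connected, $n\geq3$, and the prescribed ends preserve orientation.

Starting from $s_0=s$, set $s_{j+1}=\iota_i\mu_js_j$ for $j<m$. By \eqref{word}, $w^{-1}\mu_ms_m=s$. Thus, the formula $c^i_s(j+\tau,z)=\sigma_{s_j,j}(\tau,z)$ extends to a smooth embedding
\[c^i_s:\big(\R/(m+1)\Z\big)\times\D\to M_i^+.\]
For fixed $i$, these \emph{tubes} are disjoint and use each $\sigma_{s,j}$ exactly once. The core circle of $c^i_s$ meets the middle sphere of the neck of $s$ once, transversely, and misses the other middle spheres.

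We record two properties of the tube coordinates $(\theta,z)\in(\R/(m+1)\Z)\times\D$. First, $\varphi$ preserves them, although it may change the index $s$ of the tube. Second, they look the same in every door $e$ of either manifold. Indeed, for $|t|\leq1$, the points $e(t,d_jz)$ and $e(t,(d_jz)^*)$ have tube coordinates $(j+t/3,z)$ and $(j-t/3,z)$, and outside the halls the tubes contain no other points.

\emph{Step 3: surgery.} Let $\Delta\subset\mathbb{C}$ be the open unit disk. Form $M_i'$ by deleting the core circle of each tube and gluing in a \emph{hub} $\Delta\times S^{n-2}$, using the identification
\[c^i_s(\theta,rv)\sim\big(re^{2\pi\sqrt{-1}\,\theta/(m+1)},v\big),\qquad 0<r<1,\quad v\in S^{n-2}.\]
In effect, each core circle is replaced by an \emph{axis} $\{0\}\times S^{n-2}$. The manifold $M_i'$ is the upper boundary of the cobordism obtained from $M_i\times[0,1]$ by attaching a $1$-handle for each neck and a $2$-handle for each tube. The middle spheres are the belt spheres of the $1$-handles, so by Step 2 the handles cancel in pairs (Theorem 5.4 of \cite{Milnor}). Hence $M_i'$ is diffeomorphic to $M_i$, preserving orientation.

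Let $U_i$ be $U_i^+$ with the core circles deleted. It is dense and open in $M_i'$, and it is connected because $n\geq3$. The map $\varphi$ restricts to a diffeomorphism $U_1\to U_2$. Fix a metric $h$ on $\Delta\times S^{n-2}$ and a cutoff function $f(r)\in[0,1]$ equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq\frac34$. Give $M_i'$ the metric that equals $fh+(1-f)g_i^+$ on each hub and $g_i^+$ elsewhere. Since $\varphi$ preserves tube coordinates, it is still an isometry.

\emph{Step 4: rooms.} We take the following disjoint connected open sets as rooms:
\begin{itemize}
\item the sets $O_x$, labeled by their plans and plan coordinates;
\item for each door $e$, the complement of the tubes in $e((0,1)\times\intr\D)$, labeled by door coordinates;
\item the sets $\sigma_{s,j}((0,1)\times(\intr\D\setminus\{0\}))$, labeled by tube coordinates;
\item the complement of the tubes in the interior of the union of all halls and necks, labeled by the identity in $M_1'$ and by $\varphi^{-1}$ in $M_2'$.
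\end{itemize}
Here $Z$ is the disjoint union of one set for each plan, one perforated cylinder, $m+1$ punctured cylinders, and a copy of the last room. The rooms have dense union, and $\varphi$ preserves labels. It remains to check the extension condition of Definition \ref{dissection} at a point $y\notin U_1$.

Suppose $y$ is not on an axis, so that it is a point of $M_1$ lying in no tile. Take a small neighborhood $N$ that misses the halls and core circles and meets only those tile closures that contain $y$. A germ of $\varphi$ in $N$ is a germ of $\varphi_x$ for one of these tiles $T_x$. By ($*$) and Lemma \ref{doors}, $\varphi_x$ preserves plans, plan coordinates, and door coordinates throughout $N$. By Step 2, it also preserves tube coordinates. Thus, it maps $N$ into $M_2'$, and it preserves both the new metrics and the labels.

Suppose instead that $y$ is on an axis, and let $N$ be the part $\{r<\frac12\}$ of its hub. Since $\varphi$ preserves tube coordinates, each germ of $\varphi$ in $N$ is a germ of the map from this hub to some hub of $M_2'$ that is the identity on $\Delta\times S^{n-2}$. This map preserves labels, and it is isometric on $N$, where the metric is $h$. We have thus constructed a connected collared dissection.

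Finally, suppose $\iota_1s\neq\iota_2s$ for some $s\in E$, and take $z\in\partial\D$. As $t\to0$ from above, $\varphi(e^1_s(t,z))$ tends to a point of the door $e^2_s$. As $t\to0$ from below, it tends to a point of the door $e^2_{\iota_1s}$. These doors are disjoint, since $\iota_1s\notin\{s,\iota_2s\}$, so $\varphi$ has no continuous extension.
\end{proof}

\section{Applications}\label{applications}
\subsection{The topology seen by minimizing geodesics}
We can now put the preceding three sections together.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be closed connected oriented manifolds of dimension $n\geq3$. Then the following are equivalent.
\begin{enumerate}
\item $M_1$ and $M_2$ have the same Euler characteristic and the same Pontryagin numbers.
\item There are metrics on $M_1$ and $M_2$ and positively oriented orthonormal frames $u_i$ such that $(M_1,u_1)$ and $(M_2,u_2)$ are $1$-congruent.
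\item For every $1\leq\Lambda<2$, there are non-isometric metrics on $M_1$ and $M_2$ and positively oriented orthonormal frames $u_i$ such that $(M_1,u_1)$ and $(M_2,u_2)$ are $\Lambda$-congruent.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly, (3) implies (2). If (2) holds, then Cartan's lemma gives an orientation-preserving isometry between the complements of the cut loci. It preserves the Euler and Pontryagin forms, and the cut loci have measure zero, so integration gives (1).

Assume (1), and take the metrics and nets of Proposition \ref{equalcensus}. Let $x,x'\in P_1$ have the same type, with $d(x,x')>4$. The point $x$ has a neighbor in the adjacency graph, and this neighbor is neither equal nor adjacent to $x'$. Hence the transposition $(x\ x')$ is not an automorphism of the graph. Composing with it if necessary, we get a type-preserving bijection $\beta:P_1\to P_2$ that is not an isomorphism of adjacency graphs. Since $\iota_i$ determines the adjacency graph of $M_i$, this forces $\iota_1\neq\iota_2$. Proposition \ref{connect} now gives a connected collared dissection whose isometry has no continuous extension, and Proposition \ref{cutloci} gives (3).
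\end{proof}

In odd dimensions, the first condition is automatic.

\begin{corollary}
Let $M$ be a closed connected orientable manifold of odd dimension $n\geq3$. Then there are metrics on $M$ and $S^n$, points $p\in M$ and $q\in S^n$, and an isometry $M\setminus\Cut(p)\to S^n\setminus\Cut(q)$ taking $p$ to $q$.
\end{corollary}

Thus, the curvature along minimizing geodesics does not detect simple connectivity, or even whether the manifold is a boundary.

\subsection{Ambrose's problem for minimizing geodesics}
We return to simply connected manifolds.

\begin{corollary}\label{ambrose}
Let $1\leq\Lambda<2$. Every closed simply connected manifold of dimension $n\geq3$, and in particular $S^n$, carries two non-isometric metrics that are $\Lambda$-congruent at suitable frames. For every $n\geq4$, there are $\Lambda$-congruent closed simply connected $n$-manifolds that are not homotopy equivalent.
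\end{corollary}
\begin{proof}
For the first statement, apply Theorem \ref{main} with $M_1=M_2$. For the second, use $S^2\times S^2$ and $\CP^2\#\overline{\CP}{}^2$ if $n=4$, use $S^n$ and $S^2\times S^{n-2}$ if $n\geq5$ is odd, and use $S^n$ and $(S^2\times S^{n-2})\#(S^3\times S^{n-3})$ if $n\geq6$ is even. In each pair, both manifolds are oriented boundaries and their Euler characteristics agree, while their cohomology rings differ.
\end{proof}

The two metrics in Corollary \ref{ambrose} cannot both be real-analytic, since a germ of an isometry between complete simply connected real-analytic Riemannian manifolds extends to a global isometry (Section VI.6 of \cite{KobayashiNomizu}). The construction also has no counterpart for surfaces, where the tubes in Proposition \ref{connect} cannot be moved past one another. This is consistent with the results of Hebda and Itoh.

The bound $\Lambda<2$ comes from \eqref{noreturn}. After that time, a geodesic may reenter the ball $D_i$, where the metric was changed without regard to the labels. We do not know whether non-isometric closed simply connected manifolds can be $\Lambda$-congruent for some $\Lambda\geq2$.

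\begin{thebibliography}{99}

\bibitem{Ambrose} W. Ambrose, \emph{Parallel translation of Riemannian curvature}, Ann. of Math. (2) \textbf{64} (1956), 337--363.

\bibitem{AndersonPutnam} J. E. Anderson and I. F. Putnam, \emph{Topological invariants for substitution tilings and their associated $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 509--537.

\bibitem{Angulo} P. Angulo Ardoy, \emph{Linking curves, sutured manifolds and the Ambrose conjecture for generic $3$-manifolds}, arXiv:1509.02125.

\bibitem{CheegerEbin} J. Cheeger and D. G. Ebin, \emph{Comparison theorems in Riemannian geometry}, North-Holland, 1975.

\bibitem{Erickson} J. W. Erickson, \emph{Intrinsic holonomy and curved cosets of Cartan geometries}, arXiv:2109.05350.

\bibitem{Hebda87} J. J. Hebda, \emph{Parallel translation of curvature along geodesics}, Trans. Amer. Math. Soc. \textbf{299} (1987), 559--572.

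\bibitem{Hebda94} J. J. Hebda, \emph{Metric structure of cut loci in surfaces and Ambrose's problem}, J. Differential Geom. \textbf{40} (1994), 621--642.

\bibitem{Hebda10} J. J. Hebda, \emph{Heterogeneous Riemannian manifolds}, Int. J. Math. Math. Sci. (2010), Article ID 187232.

\bibitem{Itoh} J. Itoh, \emph{The length of a cut locus on a surface and Ambrose's problem}, J. Differential Geom. \textbf{43} (1996), 642--651.

\bibitem{KKNO} U. Karras, M. Kreck, W. D. Neumann, and E. Ossa, \emph{Cutting and pasting of manifolds; $SK$-groups}, Publish or Perish, 1973.

\bibitem{KobayashiNomizu} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry, Vol. I}, Interscience, 1963.

\bibitem{LevittRourke} N. Levitt and C. Rourke, \emph{The existence of combinatorial formulae for characteristic classes}, Trans. Amer. Math. Soc. \textbf{239} (1978), 391--397.

\bibitem{Milnor} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

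\bibitem{Thom} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\bibitem{Wall} C. T. C. Wall, \emph{Determination of the cobordism ring}, Ann. of Math. (2) \textbf{72} (1960), 292--311.

\bibitem{Weinstein} A. Weinstein, \emph{The cut locus and conjugate locus of a Riemannian manifold}, Ann. of Math. (2) \textbf{87} (1968), 29--41.

\end{thebibliography}

\end{document}
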